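\documentclass[a4paper,11pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb}
\usepackage{bm}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\x}{\bm x}
\newcommand{\ii}{{\rm i}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\area}{\operatorname{ar}}

\theoremstyle{plain}
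\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Desingularizing triple points]{Embedded minimal surfaces desingularizing triple points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct connected, properly embedded minimal surfaces in $\R^3$ whose tangent cone at infinity is a union of $n\ge3$ planes, any three of which meet only at the origin. The surfaces have quadratic area growth, one end, infinite genus and no period. For $n=3$ they desingularize a triple point, just as Scherk's singly periodic surface desingularizes a double line. The construction applies to every triple of planes in general position, and to almost every $n$-tuple, once the arrangement has been sufficiently flattened in the vertical direction. The surfaces are obtained by opening infinitely many nodes, which we place at the poles of a complex solution of the Toda lattice.
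\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Minimal surfaces that cross along a curve can often be replaced by a single embedded one. The local model for this operation is Scherk's singly periodic surface, or \emph{Scherk tower}, which looks from far away like two planes meeting along a line; see \cite{T96,K97}. A generic immersed surface also has triple points, where three sheets cross. They are excluded by hypothesis from the general desingularization theorem described by Kapouleas in \cite{K11}, and the first missing ingredient is a model. This leads to the following problem.
\begin{quote}
Is there a properly embedded minimal surface in $\R^3$ that looks from far away like three planes with a single common point?
\end{quote}

The same problem arises in the classification of minimal surfaces by their \emph{density at infinity}, the limit of $\operatorname{Area}(M\cap B_R)/\pi R^2$. A connected, properly embedded minimal surface of density two is a catenoid or a Scherk tower. This was conjectured by Meeks, proved by Meeks and Wolf \cite{MW} when the symmetry group is infinite, and recently proved in general by Bi \cite{Bi}. In higher finite density, the examples known to us either have finite total curvature, or are singly periodic with Scherk ends \cite{Ka,T96,CCL}. For all of them, the tangent cone at infinity consists of half-planes with a common boundary line. So one may ask whether finite density and infinite genus always force periodicity, as they do in density two.

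\medskip

We answer the first question positively, and the second negatively in every integer density $n\ge3$.

Our starting point is the work of Chen and Traizet on stacking disorder \cite{CT}. Building on \cite{T02,MT}, they open infinitely many nodes at once by an Implicit Function Theorem in a space of sequences, with the \emph{differences} between consecutive nodes as variables. They stack infinitely many tori with one neck at each level. We stack $n$ planes with infinitely many necks at each level, lined up along $n(n-1)$ rays.

Two new difficulties appear. First, every neck now interacts with infinitely many others, so the balancing equations do not decouple. We solve them explicitly with the Toda lattice. Second, the linearized equations are no longer diagonal. We prove that they are invertible in a space where the differences between consecutive displacements of the nodes are square summable.

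The method is perturbative, and the planes have to be nearly parallel. In particular, the case of three mutually orthogonal planes remains open.

\subsection{Mathematical setting}

We identify $\R^3$ with $\C\times\R$, with coordinates $(z,x_3)$, and use a dot for the real scalar product. Given $\lambda=(\lambda_1,\dots,\lambda_n)\in\C^n$ with $n\ge 3$, and $t>0$, consider the planes
\[
\Pi^t_j=\{x_3=t\Re(\lambda_jz)\},\qquad 1\le j\le n.
\]
Every finite set of planes through the origin has this form with $t=1$ after a rotation. Decreasing $t$ flattens the arrangement.

\begin{hypothesis}[General position]\label{hyp:general}
The differences $\lambda_i-\lambda_j$, $i<j$, are pairwise linearly independent over $\R$.
\end{hypothesis}

It implies that any three of the planes meet only at the origin. For $n=3$ the two conditions are equivalent.

We say that $M$ \emph{desingularizes} the planes if $M$ is a connected, properly embedded minimal surface without boundary, and $R^{-1}M$ converges as a varifold, when $R\to\infty$, to the union of the planes with multiplicity one. Then $M$ has density $n$ at infinity.

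\subsection{Definitions and main result}

Let
\[
a_j=\frac{(-1)^{j-1}}{\prod_{l\ne j}(\lambda_j-\lambda_l)},\qquad
\Theta(z)=\sum_{j=1}^n a_je^{\lambda_jz},\qquad
Q_k=\det\big(\Theta^{(a+b)}\big)_{0\le a,b<k}
\]
for $1\le k\le n$, and $Q_0=1$.

\begin{definition}
The \emph{nodes of level $k$} are the zeros of $Q_k$, $1\le k\le n-1$. Their set is denoted by $Z_k$, and $Z=\bigcup Z_k$ is the \emph{node configuration}.
\end{definition}

We number the sheets from top to bottom. A node of level $k$ will become a neck between the sheets $k$ and $k+1$.

\begin{hypothesis}[Separation]\label{hyp:separate}
The sets $Z_1,\dots,Z_{n-1}$ are pairwise disjoint.
\end{hypothesis}

We call $\lambda$ \emph{admissible} if both hypotheses hold.

\begin{theorem}\label{thm:main}
If $\lambda$ is admissible, then for every sufficiently small $t>0$ there is a minimal surface $M_t=-M_t$ that desingularizes $\Pi_1^t,\dots,\Pi_n^t$. Every non-collinear triple $\lambda\in\C^3$ is admissible, and so is almost every $\lambda\in\C^n$ for each $n\ge4$.
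\end{theorem}

\begin{theorem}\label{thm:asymptotic}
The surface $M_t$ has one end, infinite genus, bounded curvature and a finite symmetry group. For each of the two half-lines of $\Pi_i^t\cap\Pi_j^t$, there are points $c_m$ going to infinity in the direction of that half-line such that $M_t-c_m$ converges smoothly to a Scherk tower with wings parallel to $\Pi^t_i$ and $\Pi^t_j$.
\end{theorem}

Section~\ref{sec:examples} describes the configurations and shows that admissible ones abound. The surfaces are built in Section~\ref{sec:construction}, and Theorem~\ref{thm:asymptotic} is proved in Section~\ref{sec:convergence}. Two ingredients are postponed to the end: the analysis of a single neck (Section~\ref{sec:necks}) and the non-degeneracy of the configuration (Section~\ref{sec:nondeg}).

Throughout, $C$ and $\epsilon$ denote positive constants that depend on $\lambda$ but not on $t$, and may change from line to line.

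\section{Configurations and examples}\label{sec:examples}

\subsection{Balancing}

For $I\subset\{1,\dots,n\}$, let $\lambda_I=\sum_{i\in I}\lambda_i$, let $a_I=\prod_{i\in I}a_i$, and let $V_I$ be the Vandermonde determinant of $(\lambda_i)_{i\in I}$. We abbreviate $I\cup\{i\}$ to $Ii$. By the Cauchy--Binet formula,
\begin{equation}\label{eq:Q}
Q_k=\sum_{|I|=k}c_Ie^{\lambda_Iz},\qquad
c_I=a_IV_I^2=\frac{(-1)^{k(k-1)/2}\prod_{i\in I}(-1)^{i-1}}{\prod_{i\in I,\,j\notin I}(\lambda_i-\lambda_j)}.
\end{equation}
In particular $Q_n$ has no zeros. The limit shape of the $k$-th sheet will be given by
\[
U_k=\log|Q_k/Q_{k-1}|,\qquad 1\le k\le n.
\]

\begin{proposition}\label{prop:balance}
Let $\lambda$ be admissible. Then $U_{n+1-k}(z)=-U_k(-z)$. Near $p\in Z_k$, the function $U_k+U_{k+1}$ is harmonic and
\begin{equation}\label{eq:balance}
U_k-U_{k+1}=2\log|z-p|+O(|z-p|^2).
\end{equation}
\end{proposition}

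\begin{proof}
Passing to complements in \eqref{eq:Q} gives $Q_{n-k}(z)=\pm e^{(\lambda_1+\dots+\lambda_n)z}Q_k(-z)$, hence the symmetry. The sum $U_k+U_{k+1}=\log|Q_{k+1}/Q_{k-1}|$ is harmonic near $p$ by Hypothesis~\ref{hyp:separate}. The Desnanot--Jacobi identity gives the Toda equation
\[
Q_kQ_k''-Q_k'^2=Q_{k-1}Q_{k+1}.
\]
So $p$ is a simple zero of $Q_k$, and $U_k-U_{k+1}=-\log|(\log Q_k)''|$. Finally, $(\log Q_k)''=-(z-p)^{-2}+O(1)$.
\end{proof}

The absence of a linear term in \eqref{eq:balance} is the balancing condition of \cite{T02}. The absence of a constant term allows all the necks to have asymptotically the same size.

\subsection{Behavior at infinity}\label{ssec:rays}

To an ordered pair $\alpha=(i,j)$, $i\ne j$, we associate
\[
\kappa=|\lambda_j-\lambda_i|,\qquad e_\alpha=\frac{-\ii\kappa}{\lambda_j-\lambda_i},\qquad R_\alpha=\R_+e_\alpha.
\]
The \emph{rays} $R_\alpha$ are distinct by Hypothesis~\ref{hyp:general}, and cut the plane into \emph{sectors}. Let $d(z)$ be the distance from $z$ to their union. On $R_\alpha$ we have $\Re(\lambda_iz)=\Re(\lambda_jz)$, and there is no other coincidence among the numbers $\Re(\lambda_lz)$. Let $I=I_\alpha$ be the set of $l$ with $\Re(\lambda_lz)>\Re(\lambda_iz)$ on $R_\alpha$. The \emph{level} of the ray is $k=|I|+1$.

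Let $\overline U_k(z)$ be the $k$-th largest of the numbers $\Re(\lambda_lz)$. Its gradient $\overline q_k$ is constant on each sector. The difference $\overline U_k-\overline U_{k+1}$ vanishes exactly on the rays of level $k$. Such rays exist, because the order of the numbers $\Re(\lambda_l z)$ is reversed by $z\mapsto -z$.

Fix a smooth partition of unity $(\chi_\alpha)$ on $\C^*$, homogeneous of degree $0$, such that the support of $\chi_\alpha$ lies in $\{z\cdot e_\alpha>0\}$ and meets no ray other than $R_\alpha$. Choose a zero $p_\alpha$ of $c_{Ii}e^{\lambda_iz}+c_{Ij}e^{\lambda_jz}$, and define coordinates $(s,y)$ and a function $S$ by
\[
z=p_\alpha+(s+\ii y)e_\alpha,\qquad S=\log\Big|\frac2\kappa\sin\frac{\kappa(s+\ii y)}2\Big|.
\]
These choices, and all later ones, are made compatibly with $z\mapsto-z$.

\begin{lemma}\label{lem:rays}
Apart from finitely many, the nodes are the points
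\[
p_{\alpha,m}=p_\alpha+2\pi m\kappa^{-1}e_\alpha+O(e^{-\epsilon m}),\qquad m\ge m_0,
\]
and $p_{\alpha,m}$ has the level $k$ of $R_\alpha$. On the support of $\chi_\alpha$, for large $|z|$ and up to errors $O(e^{-\epsilon|z|})$, we have
\[
U_k-U_{k+1}=2S,\qquad U_k+U_{k+1}=\Re((\lambda_i+\lambda_j)z)+\mathrm{const},\qquad U_l=\overline U_l+\mathrm{const}
\]
for $l\ne k,k+1$. The first relation holds at any fixed distance from the nodes. All three may be differentiated.
\end{lemma}

\begin{proof}
On the support of $\chi_\alpha$, one term of $Q_l$ dominates all the others by a factor $e^{\epsilon|z|}$ if $l\ne k$. In $Q_k$, the larger of the terms $Ii$ and $Ij$ dominates the remaining terms in the same way. The lemma follows from Rouch\'e's theorem and Cauchy's estimates. The additive constant in the first relation vanishes by \eqref{eq:balance}.
\end{proof}

In particular the nodes are uniformly separated. At any fixed distance from them, $U_k-\overline U_k$ is bounded, while $\nabla U_k-\overline q_k$ and the higher derivatives of $U_k$ are $O(e^{-\epsilon d})$.

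\subsection{Three planes}

Let $n=3$ and let $\lambda$ be non-collinear. At a common zero of $Q_1=\Theta$ and $Q_2=\Theta\Theta''-\Theta'^2$, we have $\Theta=\Theta'=0$. So the vector $(a_je^{\lambda_jz})_j$ is proportional to $(1/\prod_{l\ne j}(\lambda_j-\lambda_l))_j$, that is,
\[
e^{\lambda_1z}=-e^{\lambda_2z}=e^{\lambda_3z}.
\]
Taking absolute values gives $z=0$, which is not a solution. Hence $\lambda$ is admissible.

\subsection{More planes}

We use the following theorem of Ax \cite{Ax}. If $f_1,\dots,f_n$ are holomorphic on a connected complex manifold and linearly independent over $\Q$ modulo constants, then $\C(f_1,\dots,f_n,e^{f_1},\dots,e^{f_n})$ has transcendence degree at least $n+\operatorname{rank}(df)$ over $\C$.

\begin{proposition}
Almost every $\lambda\in\C^n$ is admissible.
\end{proposition}

\begin{proof}
Only Hypothesis~\ref{hyp:separate} needs an argument. For real $\lambda_1>\dots>\lambda_n$ all $a_j$ are positive, so $Q_k(0)>0$. Hence the rational function $Q_k(0)$ is non-zero for almost every $\lambda$.

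For $\mu\in\C^n$ with distinct entries, let $F_k(\mu,w)=\sum_{|I|=k}c_I(\mu)\prod_{i\in I}w_i$. Then $Q_k(z)=z^{k(n-k)}F_k(z\lambda,e^{z\lambda})$ for $z\ne0$. It suffices to show that, for $1\le k<l\le n-1$, the analytic set
\[
E=\{\mu: F_k(\mu,e^\mu)=F_l(\mu,e^\mu)=0\}
\]
has dimension at most $n-2$, since $\C^*E$ then has measure zero.

For fixed $\mu$, the polynomial $F_k(\mu,\cdot)$ is irreducible. Indeed, two non-constant factors would be homogeneous in complementary sets of variables, and every $k$-element set $I$ would meet the first of these in the same number of elements. So the algebraic set $\{F_k=F_l=0\}$ has dimension at most $2n-2$. By Ax's theorem, a piece of hypersurface in $E$ must then lie in a hyperplane $\sum r_j\mu_j=\mathrm{const}$, with $r\in\Q^n\setminus\{0\}$.

On this hyperplane, $e^{\mu_I}$ and $e^{\mu_J}$ are proportional only if the difference $1_I-1_J$ of the indicator vectors is a multiple of $r$. There is a $k$-element set $I$ with no such partner $J\ne I$ of size $k$. This is clear unless $r_i>0>r_j$ for some $i,j$. In that case take $I$ containing both or neither of $i$ and $j$, which is possible as $n\ge3$. Non-proportional exponentials are linearly independent over the rational functions, so $F_k(\mu,e^\mu)$ does not vanish identically on the hyperplane. This is a contradiction.
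\end{proof}

\subsection{Historical remarks}

The solution of the open Toda lattice by Hankel determinants is classical; see \cite{Mo}. Balancing equations with necks of equal size are Bethe equations. Their relation to flags in the kernel of a differential operator, used in Section~\ref{ssec:flags}, is due to Mukhin and Varchenko \cite{MV} in the polynomial case.

Other ideas in the proof are also borrowed. Matching Cauchy data on a neck follows Mazzeo and Pacard \cite{MP}. Cutting a tower along the nodal lines of a Jacobi field is modeled on an argument of Montiel and Ros \cite{MR}. Section~\ref{ssec:positivity} combines the chamber minors of \cite{BFZ} with a positivity argument of the kind used by Neumann and Zagier \cite{NZ} for ideal triangulations.

\section{Construction}\label{sec:construction}

We fix an admissible $\lambda$, and set $\ell=\log(2/t)$.

\subsection{Parameters}\label{ssec:parameters}

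We surround each node $p$ by a \emph{cell} $C_p$. The cell of $p_{\alpha,m}$ is the rectangle
\[
C_{\alpha,m}=\{|s-2\pi m/\kappa|<\pi/\kappa,\ |y|<\epsilon_0m\}.
\]
We take $\epsilon_0$ small and then $m_0$ large, so that this rectangle lies in $\{\chi_\alpha=1\}$ and its closure contains just one node, close to its center. The cell of any remaining node is the disk $D(p,2\rho)$. The radius $\rho$ is fixed so small that all cells are disjoint and $D(p_{\alpha,m},2\rho)$ lies in the middle half of $C_{\alpha,m}$. Let
\[
D_p=D(p,\rho),\qquad \Omega_k=\C\setminus\bigcup_{p\in Z_{k-1}\cup Z_k}D_p\qquad(Z_0=Z_n=\emptyset).
\]
At a node or a ray of level $k$, the superscripts $+$ and $-$ refer to the sheets $k$ and $k+1$.

A \emph{variation} is a pair $\x=(\dot U,\xi)$, where $\xi=(\xi_p)_{p\in Z}$ is a sequence of complex numbers and $\dot U_1,\dots,\dot U_n\in H^1_{\rm loc}(\C\setminus Z)$ are real functions with $\dot U_k+\xi_p\cdot\nabla U_k\in H^1(C_p)$. One should think of $\xi_p$ as the displacement of the node $p$, and of $\dot U_k$ as the first order change of $U_k$. Let $\wh X$ be equal to $\xi_p$ on $C_p$ and to $0$ outside the cells, and define
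\[
\wh\omega_k=\nabla\dot U_k+\nabla^2U_k\,\wh X,\qquad
g_p=\text{mean on $\partial D_p$ of }\ \dot U^+-\dot U^-+\xi_p\cdot\nabla(U^+-U^-).
\]
We write $\xi_{\alpha,m}$ for the displacement of $p_{\alpha,m}$. Let $Z^*$ be the finite set of nodes other than the $p_{\alpha,m}$ with $m>m_0$. Let $\cH$ be the completion of the compactly supported variations for the norm
\[
\|\x\|^2=\sum_k\int_\C|\wh\omega_k|^2+\sum_pg_p^2+\sum_{\alpha,m}|\xi_{\alpha,m+1}-\xi_{\alpha,m}|^2
+\sum_{p\in Z^*}\Big(|\xi_p|^2+\sum_k\int_{\partial D_p}\dot U_k^2\Big).
\]
By the Cauchy--Schwarz and Poincar\'e inequalities,
\begin{equation}\label{eq:growth}
|\xi_p|\le C(1+|p|)^{1/2}\|\x\|,\qquad \|\dot U_k\|_{H^1(\Omega_k\cap D(0,R))}\le C(1+R)^{C}\|\x\|.
\end{equation}
So the elements of $\cH$ are variations. We call $\x$ \emph{symmetric} if $\dot U_{n+1-k}(z)=-\dot U_k(-z)$ and $\xi_{-p}=-\xi_p$. The symmetric variations are the fixed points of an isometric involution of $\cH$.

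\medskip

We also need a smooth version $X$ of $\wh X$. Let $X_\alpha(s)$ be equal to $\xi_{\alpha,m}$ on the middle half of $C_{\alpha,m}$, and interpolate with the same cut-off function in every period. Put $X=\sum\chi_\alpha X_\alpha$ outside a large disk, and extend it inside, linearly in $\xi$, so that $X=\xi_p$ on every $D(p,2\rho)$. Outside the cells we have $d(z)\ge\epsilon|z|-C$. With \eqref{eq:growth}, this gives for every $\epsilon>0$
\begin{equation}\label{eq:X}
\|DX\|^2_{C^2(\C)}+\int_\C e^{-\epsilon d}\Big(|X-\wh X|^2+\|DX\|^2_{C^2(D(z,1))}\Big)\le C_\epsilon\|\x\|^2.
\end{equation}
Define
\[
v_k=\dot U_k+X\cdot\nabla U_k,\qquad \omega_k=\nabla\dot U_k+\nabla^2U_k\,X=\nabla v_k-DX^T\nabla U_k.
\]
Then $v_k\in H^1_{\rm loc}(\C)$, and
\begin{equation}\label{eq:v}
\|\omega_k\|_{L^2(\C)}+\|e^{-\epsilon d}\nabla v_k\|_{L^2(\C)}+\|v^+-v^-\|_{L^2(R_\alpha)}\le C_\epsilon\|\x\|.
\end{equation}
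The first two bounds follow from \eqref{eq:X}. The third follows from the second by the trace and Poincar\'e inequalities, because $g_p$ is the mean of $v^+-v^-$ on $\partial D_p$.

For a function $f$ on $\Omega_k$, let
\[
|f|_j^2=\int_{\Omega_k}\|f\|^2_{C^{j,1/2}(\Omega_k\cap D(z,\rho/4))}.
\]
This norm controls both the $L^2$ norm and the uniform H\"older norm. Our parameter space $\cX$ consists of the symmetric $\x\in\cH$ such that $v^\pm$ are harmonic in each $D_p$ and
\[
\|\x\|_\cX=\|\x\|+\sum_k|\omega_k|_1<\infty .
\]

\subsection{Scherk towers}\label{ssec:scherk}

In orthonormal coordinates $(y_1,y_2,y_3)$, the Scherk tower with period $2\pi/\kappa'$, whose wings make an angle $\beta$ with the plane $y_3=0$, is given by
\begin{equation}\label{eq:scherk}
\tau^2\cosh^2\frac{y_3}\tau=\frac4{\kappa'^2}\Big(\sin^2\frac{\kappa'y_1}2+\cos^2\beta\,\sinh^2\frac{\kappa'y_2}{2\cos\beta}\Big),\qquad \tau=\frac{2\sin\beta}{\kappa'}.
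\end{equation}
Its wings are asymptotic to $|y_3|=|y_2|\tan\beta+\tau\log\cot\beta$.

For $\alpha=(i,j)$, take the tower centered at the origin whose wings are parallel to $\Pi_i^t$ and $\Pi_j^t$, and whose period projects horizontally to $2\pi e_\alpha/\kappa$. Its frame is $O(t)$-close to $(e_\alpha,\ii e_\alpha,\partial_{x_3})$, and $\kappa'=\kappa+O(t^2)$, $\tau=t+O(t^3)$. Solving \eqref{eq:scherk} for $x_3$ gives the following description. Outside the disks of radius $\rho/2$ centered at the points of $2\pi\kappa^{-1}\Z e_\alpha$, the tower consists of the graphs of $t(S^{t,\pm}\pm\ell)$, where $S^{t,-}(z)=-S^{t,+}(-z)$ and
\[
S^{t,\pm}(z)\to\tfrac12\Re((\lambda_i+\lambda_j)z)\pm S(p_\alpha+z)\qquad(t\to0),
\]
uniformly with all derivatives. On the two sides of the axis, $S^{t,+}$ approaches affine functions $\Re(\lambda_iz)+\delta^t_{ij}$ and $\Re(\lambda_jz)+\delta^t_{ji}$ exponentially fast, uniformly in $t$.

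\subsection{Opening nodes}\label{ssec:opening}

For $q\in\R^2$, let
\[
A_t(q)=\frac{\sqrt{1+t^2|q|^2}-1}{t^2},\qquad P_t=\nabla A_t,\qquad T_t(q)=A_t(q)\,\mathrm{Id}-q\otimes P_t(q).
\]
These are smooth at $t=0$, with $A_0(q)=|q|^2/2$. The graph of $tu$ is minimal if and only if $\Div P_t(\nabla u)=0$.

Let $u^\pm$ be functions defined near the circle $|z|=\rho$ in its exterior, with boundary values $h=(h^+,h^-)\in C^{2,1/2}(S^1)^2$. We measure $h$ modulo the addition of a common constant to $h^+$ and $h^-$. Fix $K$ such that the boundary values of $(U^+,U^-)$ on every $\partial D_p$ have norm at most $K-1$. Let $e_r=z/|z|$, and let $\Lambda$ be the Dirichlet-to-Neumann operator of the unit disk. The next proposition is proved in Section~\ref{sec:necks}.

\begin{proposition}\label{prop:neck}
For small $t>0$ there is a map $\nu_t=(\nu_t^+,\nu_t^-)$ from $\{\|h\|\le K\}$ to $C^{1,1/2}(S^1)^2$, equivariant under the point reflection of $\R^3$, with the following properties.
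\begin{enumerate}
\item[(a)] $\int(\nu_t^++\nu_t^-)\,d\theta=0$. If $\nu_0^\pm(h)=\pm1+\Lambda h^\pm$, then the supremum and the Lipschitz constant of $\nu_t-\nu_0$ tend to $0$ with $t$.
\item[(b)] Assume that $u^\pm$ are $C^{2,1/2}$ solutions of $\Div P_t(\nabla u^\pm)=0$ and satisfy, on the circle,
\begin{equation}\label{eq:match}
\rho P_t(\nabla u^\pm)\cdot e_r=\nu^\pm_t(h),\qquad F:=\sum_\pm\int_{|z|=\rho}T_t(\nabla u^\pm)e_r=0.
\end{equation}
Then the graphs of $t(u^\pm\pm\ell)$ are joined smoothly by an embedded minimal annulus in the cylinder $|z|\le\rho$. For fixed $t$, this annulus depends continuously on $h$ in $C^2$, and has bounded area and curvature.
\item[(c)] The functions $S^{t,\pm}$ satisfy \eqref{eq:match}.
\end{enumerate}
\end{proposition}

\subsection{The approximate surface}\label{ssec:approx}

We must position the towers so that their wings fit together. For each $i$, we choose one constant $b_i^t$ in each sector, subject to the following rules. The constant increases by $2\delta^t_{ij}$ when we cross $R_{(i,j)}$ or $R_{(j,i)}$ towards the side where $\Re(\lambda_iz)>\Re(\lambda_jz)$. It does not change across the rays that do not involve $i$. It takes opposite values in opposite sectors. When we turn counterclockwise, opposite rays contribute opposite jumps, so there is exactly one solution. At $t=0$, by Proposition~\ref{prop:balance} and Lemma~\ref{lem:rays}, it is given by the limits of $U_k-\overline U_k$ in the sectors.

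Translating the graphs of $S^{t,\pm}$ by $(c,b)\in\C\times\R$ adds $b-\Re(\lambda_ic)$ to the constants of both wings of slope $\lambda_i$, and similarly for $j$. So there is a unique translation with $c=p_\alpha+\xi^t_\alpha$ and $\xi_\alpha^t\perp e_\alpha$ that gives the four wings the constants chosen in the two adjacent sectors. Moreover $\xi^t_\alpha\to0$.

On the support of $\chi_\alpha$, let $S^t_{\alpha,k}$ and $S^t_{\alpha,k+1}$ be the translated functions, where $k$ is the level of $R_\alpha$. For the other sheets, let $S^t_{\alpha,l}$ be $\overline U_l$ plus the chosen constant. Put $\wt U^t_k=\sum_\alpha\chi_\alpha S^t_{\alpha,k}$.

Let $X^t$ be the smooth field associated to the sequence equal to $\xi_\alpha^t$ at all $p_{\alpha,m}$ and to $0$ at the other nodes. Let $\chi$ be a fixed radial cut-off function, vanishing on a large disk and equal to $1$ near infinity. We define
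\[
\Phi^t=\mathrm{id}+X^t,\qquad W^t_k=U_k+\chi\,(\wt U_k^t\circ\Phi^t-\wt U^0_k),\qquad q_k^t=(D\Phi^t)^{-T}\nabla W^t_k.
\]
Then $X^t$ and $W_k^t-U_k$ tend to $0$ uniformly on $\Omega_k$ with all derivatives. Also $q^t_k-\overline q_k$ and the derivatives of $q_k^t$ are $O(e^{-\epsilon d})$ uniformly in $t$. After decreasing $\epsilon$, it follows that
\begin{equation}\label{eq:qt}
\sup_{\Omega_k}e^{\epsilon d}\,|D^j(q_k^t-\nabla U_k)|\to0\qquad(j=0,1,2).
\end{equation}

\subsection{The equations}\label{ssec:equations}

For small $\x\in\cX$, the map $\Phi=\Phi^t+X$ is a diffeomorphism of $\C$, and a translation near each $D_p$. Define $u_k$ on $\Phi(\Omega_k)$ and $q_k$ on $\Omega_k$ by
\[
u_k\circ\Phi=W_k^t+v_k,\qquad q_k=(\nabla u_k)\circ\Phi.
\]
The $k$-th sheet of our surface will be the graph of $t\big(u_k+(n+1-2k)\ell\big)$. Let $h_p$ and $F_p$ be the quantities $h$ and $F$ of Section~\ref{ssec:opening} on the circle $\Phi(\partial D_p)$.

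We collect all the equations in a linear functional $\cF_t(\x)$. Objects attached to a second variation $\x'$ carry a prime. If $\x'$ has compact support, let
\begin{equation}\label{eq:weak}
\cF_t(\x)\x'=\sum_k\int_{\Omega_k}\partial_{\x'}\big(A_t(q_k)\det D\Phi\big)+\sum_{p,\pm}\int_{\partial D_p}\nu_t^\pm(h_p)\,v'^{\pm}\,d\theta,
\end{equation}
where $\partial_{\x'}$ is the pointwise derivative with respect to $\x$ in the direction $\x'$. Set $H_k=\det D\Phi\,(\Div P_t(\nabla u_k))\circ\Phi$. Integration by parts gives
\begin{multline}\label{eq:strong}
\cF_t(\x)\x'=-\sum_k\int_{\Omega_k}H_k\,(v'_k-X'\cdot q_k)\\
+\sum_{p,\pm}\int_{\partial D_p}\big(\nu_t^\pm(h_p)-\rho P_t(q^\pm)\cdot e_r\big)v'^{\pm}\,d\theta-\sum_p\xi'_p\cdot F_p.
\end{multline}
So $\cF_t(\x)=0$ means that all sheets are minimal and that \eqref{eq:match} holds at every node.

Let $\cY$ be the space of bounded functionals on $\cH$, invariant under the involution, whose restriction to the compactly supported variations with $\xi'=0$ has the form $\sum_k\big(\int_{\Omega_k}f_k\dot U_k'+\int_{\partial\Omega_k}b_k\dot U'_k\big)$, and for which the norm
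\[
\|\cdot\|_{\cH^*}+\sum_k|f_k|_0+\Big(\sum_{p,\pm}\|b^\pm\|^2_{C^{1,1/2}(\partial D_p)}\Big)^{1/2}
\]
is finite. For $\x\in\cX$ and compactly supported $\x'$, define
\begin{equation}\label{eq:J}
\cJ(\x,\x')=-\sum_k\int_{\C\setminus Z}\dot U'_k\,\Delta\dot U_k+2\pi\sum_p\xi'_p\cdot\nabla(v^+-v^-)(p).
\end{equation}
Here $\Delta\dot U_k$ is a measure, which includes the jumps of the normal derivative across $\partial\Omega_k$.

\begin{proposition}\label{prop:map}
The operator $\x\mapsto\cJ(\x,\cdot)$ is bounded from $\cX$ to $\cY$. For small $t$ and $r$, the map $\cF_t$ sends the ball $\|\x\|_\cX\le r$ to $\cY$. Moreover, $\cF_t(0)\to0$ as $t\to0$, and the Lipschitz constant of $\cF_t-\cJ$ on this ball tends to $0$ as $(t,r)\to(0,0)$.
\end{proposition}

\begin{proof}
\emph{Step 1: the case $t=0$.} Extend $u^\pm$ to the disk $\Phi(D_p)$ as $\pm\log|z-\Phi(p)|+f^\pm$, with $f^\pm$ harmonic. Then $\nu_0^\pm/\rho$ is the radial derivative of the extension. Let $[u_r]$ be the outer radial derivative minus the inner one. The outer and inner values of $T_0e_r$ differ by $-[u_r]\nabla u+O([u_r]^2)$. The integral of the inner value is $\mp2\pi\nabla f^\pm(\Phi(p))$, as we see by shrinking the circle. Hence \eqref{eq:strong} becomes, up to terms quadratic in $[u_r]$,
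\[
-\sum_k\int_{\Omega_k}H_k(v_k'-X'\cdot q_k)-\sum_{p,\pm}\int_{\partial D_p}[u^\pm_r](v'^{\pm}-\xi'_p\cdot q^\pm)+2\pi\sum_p\xi'_p\cdot\nabla(f^+-f^-)(\Phi(p)).
\]
At $\x=0$, the factors $H_k$, $[u_r^\pm]$ and $\nabla(f^+-f^-)(\Phi(p))$ vanish, the last one by \eqref{eq:balance}. So $\cF_0(0)=0$, and the derivative of $\cF_0(\cdot)\x'$ at $0$ is $\cJ(\cdot,\x')$.

\emph{Step 2: the value at $\x=0$.} Near any point $z$, the approximate sheets agree with sheets of a Scherk tower or with planes, up to $O(e^{-\epsilon|z|})$. The centers of the disks agree with those of the necks to the same order. By Proposition~\ref{prop:neck}(a) and (c), the three coefficients in \eqref{eq:strong} are $O(e^{-\epsilon|z|})$ in the relevant H\"older norms, uniformly in $t$. They tend to $0$ locally by Step 1. In view of \eqref{eq:growth}, $\cF_t(0)\to0$ in $\cY$.

\emph{Step 3: dependence on $\x$ in $\cH^*$.} It remains to show that $\cF_t(\x)-\cF_t(0)$ is the sum of a bounded linear map independent of $t$ and a map with small Lipschitz constant. By Step 1, that linear map is then $\cJ$. We have
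\[
q_k=q^t_k+D\Phi^{-T}\omega^t_k,\qquad \omega_k^t=\omega_k+DX^T(\nabla U_k-q_k^t).
\]
By \eqref{eq:X} and \eqref{eq:qt}, $|\omega_k^t-\omega_k|_1=o(1)\|\x\|$. Omitting the index $k$, we split $A_t(q)\det D\Phi=G_1+G_2$ with
\begin{align*}
G_1&=\big(A_t(q)-A_t(q^t)-P_t(q^t)\cdot(q-q^t)\big)\det D\Phi,\\
G_2&=\big(A_t(q^t)-P_t(q^t)\cdot q^t\big)\det D\Phi+P_t(q^t)\cdot\cof(D\Phi)\nabla(W^t+v).
\end{align*}

The term $G_1$ is a smooth function of $(t,q^t,D\Phi,\omega^t)$ that vanishes to second order at $\omega^t=0$. As $(t,r)\to0$, its second derivative in the directions $\x',\x''$ is therefore $\omega'^t\cdot\omega''^t$, up to an error bounded by
\[
o(1)|\omega'^t||\omega''^t|+C|\omega^t|\big(|\omega'^t||DX''|+|DX'||\omega''^t|\big)+C|\omega^t|^2|DX'||DX''|.
\]
The integral of this error is $o(1)\|\x'\|\|\x''\|$ by \eqref{eq:X} and \eqref{eq:v}, as required.

The term $G_2$ is a polynomial of degree two in $\x$, with quadratic part
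\begin{equation}\label{eq:null}
\big(A_t(q^t)-P_t(q^t)\cdot q^t\big)\det DX+P_t(q^t)\cdot\cof(DX)\nabla v.
\end{equation}
We must show that the associated bilinear form, integrated and summed over $k$, is bounded on $\cH$ and converges in norm as $t\to0$. If we replace $q_k^t$ by $\overline q_k$, the coefficients change by $O(e^{-\epsilon d})$. The resulting difference has both properties by \eqref{eq:X}, \eqref{eq:v} and \eqref{eq:qt}.

After this replacement we may integrate over $\C$, since $DX=DX'=0$ on the disks. At each point, the vectors $\overline q_1,\dots,\overline q_n$ are the gradients $\overline\lambda_1,\dots,\overline\lambda_n$ in some order. So the coefficients of $\det DX$ add up to a constant, and this term integrates to zero. The rows of $\cof(DX)$ are divergence free, so the other term reduces to integrals over the rays. Across $R_{(i,j)}$, only $\overline q^+$ and $\overline q^-$ change, and they are exchanged. We are left with
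\[
\sum_{\alpha=(i,j)}\pm\int_{R_\alpha}\big(P_t(\overline\lambda_i)-P_t(\overline\lambda_j)\big)\cdot\Big((v'^+-v'^-)\cof(DX)+(v^+-v^-)\cof(DX')\Big)\ii e_\alpha .
\]
This is bounded by \eqref{eq:X} and \eqref{eq:v}, and it is continuous in $t$.

Finally, consider the last sum in \eqref{eq:weak}. Since $\int(\nu_t^++\nu_t^-)=0$, we may subtract a common constant from $v'^\pm$ at each node. The traces of $v'^\pm$ are then square summable in $L^2(\partial D_p)$, with norm at most $C\|\x'\|$. Likewise the traces of $v^\pm$, modulo common constants, are square summable in $C^{2,1/2}$ with norm at most $C\|\x\|_\cX$. So Proposition~\ref{prop:neck}(a) gives the claim for this sum.

\emph{Step 4: the H\"older norms.} The last remark also handles the boundary coefficient in \eqref{eq:strong}. The function $H_k$ is a smooth function of $t,q_k^t,D\Phi,D^2\Phi$ and of $Dq_k^t,\omega_k^t,D\omega_k^t$, and vanishes when the last three arguments vanish. So in its differential, the first and second derivatives of $X'$ are always multiplied by $Dq_k^t=O(e^{-\epsilon d})$, by $\omega_k^t$ or by $D\omega^t_k$. By \eqref{eq:X} and \eqref{eq:qt}, this differential is bounded from $\cX$ to the norm $|\cdot|_0$, and converges as $(t,r)\to0$.
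\end{proof}

\subsection{Solving the equations}

The following is proved in Section~\ref{sec:nondeg}.

\begin{proposition}[Non-degeneracy]\label{prop:nondeg}
The operator $\cJ:\cX\to\cY$ is an isomorphism.
\end{proposition}

By Proposition~\ref{prop:map}, the map $\x\mapsto\x-\cJ^{-1}\cF_t(\x)$ is then a contraction of a small ball of $\cX$ for small $t$. Its fixed point $\x(t)$ satisfies $\cF_t(\x(t))=0$ and tends to $0$ with $t$. We define $M_t$ as the union of the $n$ sheets and of the annuli given by Proposition~\ref{prop:neck}(b). It is a connected minimal surface without boundary, and $M_t=-M_t$.

\subsection{Embeddedness}\label{ssec:embedded}

By Section~\ref{ssec:rays}, $\overline U_k-\overline U_{k+1}\ge\epsilon\dist(z,Z_k)-C$, and $W^t_k-\overline U_k$ is bounded on $\Omega_k$. The numbers $g_p$ and the gradients of the $v_k$ are bounded by $C\|\x\|_\cX$. Hence, outside the disks,
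\[
(u_k-u_{k+1})\circ\Phi\ge(\epsilon-C\|\x\|_\cX)\dist(z,Z_k)-C\ge-C.
\]
So there the $k$-th sheet lies at least $t(2\ell-C)$ above the next one.

Over a disk $\Phi(D_p)$, the neck stays between the extreme heights of its boundary, by the maximum principle. Each of the other sheets stays within $Ct$ of its boundary heights. Since $\ell\to\infty$, all these pieces are disjoint for small $t$. Thus $M_t$ is embedded. It is proper because its part over any compact subset of $\C$ is compact.

\section{Convergence to planes and towers}\label{sec:convergence}

We fix a small $t$, and complete the proofs of Theorems~\ref{thm:main} and~\ref{thm:asymptotic}.

Since $\|\x(t)\|_\cX$ is finite, $DX$, $\omega_k$ and $g_p$ tend to $0$ at infinity, the first two in $C^{1,1/2}$. So does $\nabla v_k$. Hence $\Phi(z)=z+o(|z|)$ and $v_k=o(|z|)$. It follows that $u_k(Rz)/R\to\overline U_k$ as $R\to\infty$, and that the gradients converge boundedly at every point off the rays. The graphs of the functions $t\overline U_k$ make up the planes $\Pi_j^t$ exactly once. The ball of radius $R$ meets $O(R)$ necks, each of bounded area. By dominated convergence, $R^{-1}M_t$ converges as a varifold to the union of the planes. Together with Section~\ref{sec:examples}, this proves Theorem~\ref{thm:main}.

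Let $R_\alpha$ have level $k$. Let $c_m$ be the point over $\Phi(p_{\alpha,m})$ whose height is the mean height of the two boundary curves of that neck. After translation by $-c_m$, the sheets $k$ and $k+1$ converge to those of the tower of Section~\ref{ssec:scherk}. The necks converge too, by Proposition~\ref{prop:neck}(b) and (c). The other sheets leave every compact set, because the other planes separate linearly from $\Pi_i^t\cap\Pi_j^t$. The convergence is smooth by elliptic regularity.

The curvature is bounded on the sheets since the $D^2u_k$ are bounded, and on the necks by Proposition~\ref{prop:neck}(b). Each sheet is connected near infinity, and consecutive sheets are joined by necks arbitrarily far away. So $M_t$ has one end and infinite genus.

A translation preserving $M_t$ would make its tangent cone invariant along a line, which is impossible. Hence a symmetry of $M_t$ is determined by its linear part. The linear part permutes the unit normals of the planes, and these span $\R^3$. So the symmetry group is finite, and Theorem~\ref{thm:asymptotic} is proved.

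\section{The necks}\label{sec:necks}

This section proves Proposition~\ref{prop:neck}. Here the letter $s$ denotes a coordinate on the catenoid.

\subsection{Preliminaries}

Define $L$ by $t\cosh L=\rho$, so that $L=\ell+\log\rho+O(t^2)$. On $[-L,L]\times S^1$, consider the catenoid and its normal
\[
\Sigma=(e^{\ii\theta}\cosh s,\,s),\qquad N=(-e^{\ii\theta}\sech s,\,\tanh s).
\]
Choose a smooth field $V$ with the symmetries of $N$, such that $V\cdot N=1$, and $V=(0,\coth s)$ for $|s|\ge1$. For $w$ on the cylinder, let $\|w\|$ be the uniform $C^{2,1/2}$ norm. Let $\|f\|_*$ be the uniform $C^{0,1/2}$ norm of $f\cosh s$.

The mean curvature $H(w)$ of $\Sigma+wV$ satisfies
\[
2H(w)\cosh^2s=\cL w+\cN(w),\qquad \cL=\partial_s^2+\partial_\theta^2+2\sech^2s.
\]
For $|s|\ge1$ the surface is the graph of $s+w\coth s$, and the minimal surface operator differs from the Laplacian by terms of degree at least three. Hence $\cN(w)$ is $\sech^2s$ times a function of the $2$-jet of $w$ that vanishes to second order and is smooth uniformly in $s$. Therefore, for each $K'$ and all small $\delta$,
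\begin{equation}\label{eq:N}
\|\cN(w)-\cN(\wt w)\|_*\le C_{K'}\,\delta\,\|w-\wt w\|
\end{equation}
on the set where $\|w\|\le K'$ and $\|w\sech s\|\le\delta$.

Fix a smooth even function $\chi_0(s)\ge0$, not identically zero, supported in $[-1,1]$.

\begin{lemma}\label{lem:linear}
For large $L$, given $f$ and $\gamma\in\R$, there is a unique pair $(w,\bm f)$ with $\bm f\in\R^3$ such that
\[
\cL w=f+\chi_0\,\bm f\cdot N,\qquad \iint\chi_0wN=0,\qquad \int\big(w_s(L,\theta)+w_s(-L,\theta)\big)d\theta=\gamma,
\]
and $w(L,\cdot)=-w(-L,\cdot)$ is constant. It satisfies $\|w\|+|\bm f|\le C(\|f\|_*+L|\gamma|)$.
\end{lemma}

\begin{proof}
On the Fourier modes of order $j\ge2$ in $\theta$, the Dirichlet problem is coercive. The $L^2(S^1)$ norm $\varphi(s)$ of this part of $w$ satisfies $(\varphi^2)''\ge4\varphi^2-C\|f\|_*\varphi$, so $\varphi\le C\|f\|_*$.

The homogeneous solutions are $\psi=\tanh s$ and $s\tanh s-1$ for $j=0$, and $\psi=\sech s$ and $\sinh s+s\sech s$ for $j=1$. We split each of these modes into even and odd parts, and work on $[0,L]$. The condition at $L$ is $w(L)=0$, except for the odd part of the mode $0$, where it is $w_s(L)=\gamma/4\pi$. By variation of constants, the solutions that satisfy it have the form $w_*+c\psi_L$. Here $|w_*|\le C(\|f\|_*+|\bm f|+L|\gamma|)$, and $\psi_L$ is uniformly bounded and converges to $\psi$ on compact sets.

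If the parity is opposite to that of $\psi$, then $\bm f$ does not occur, and the parity condition at $s=0$ determines $c$ with a uniform bound. Otherwise $\psi$ corresponds to a component of $N$. The parity and orthogonality conditions are then two linear equations for $c$ and the corresponding component $\bm f_*$ of $\bm f$. If this system were not uniformly invertible, we would obtain in the limit a non-zero pair $(w,\bm f_*)$, with $w$ bounded on $\R$, such that
\[
w''-j^2w+2w\sech^2s=\pm\bm f_*\chi_0\psi,\qquad \int\chi_0w\psi=0.
\]
Integrating against $\psi$ gives $\bm f_*=0$. Then $w$ is a multiple of $\psi$, hence zero, a contradiction.

The Schauder estimates complete the proof.
\end{proof}

\subsection{Existence}

We normalize $h$ so that $h^++h^-$ has mean zero. The surface $t(\Sigma+wV)$ has boundary heights $t(h^\pm\pm\ell)$ exactly when
\[
w(\pm L,\cdot)=(\pm h^\pm+\ell-L)\tanh L.
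\]
These two functions have the same mean $\mu$. Let $E^\pm$ be the harmonic extensions of their mean-free parts to the unit disk, and put
\[
w_0=\mu\,\frac{s\tanh s-1}{L\tanh L-1}+\sum_\pm\chi_1(\pm s)E^\pm(e^{\pm s-L+\ii\theta}),
\]
where $\chi_1(s)$ is $0$ for $s\le1$ and $1$ for $s\ge2$. Then $w_0$ has the required boundary values, $\iint\chi_0w_0N=0$, and
\[
\|w_0\|\le C,\qquad \|w_0\sech s\|\le C/L,\qquad \|\cL w_0\|_*\le Ce^{-L}.
\]
The Lipschitz constants with respect to $h$ obey the same bounds.

For $w$ with $\|w\|$ bounded, let $\nu^\pm(w)$ be the value of $\rho P_t\cdot e_r$ for the two graphical ends of $t(\Sigma+wV)$, on the boundary. Then
\begin{equation}\label{eq:nu}
\nu^\pm(w)=\pm1+w_s(\pm L,\cdot)+O(t^2),
\end{equation}
and the remainder also has Lipschitz constant $O(t^2)$. We solve
\begin{equation}\label{eq:neck}
2H(w)\cosh^2s=\chi_0\,\bm f\cdot N,\qquad\iint\chi_0wN=0,\qquad\int\big(\nu^+(w)+\nu^-(w)\big)d\theta=0
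\end{equation}
for $w=w_0+w_1$, where $w_1(L,\cdot)=-w_1(-L,\cdot)$ is constant. This constant shifts both boundary curves by the same height, which we undo by a vertical translation.

By Lemma~\ref{lem:linear}, \eqref{eq:N} and \eqref{eq:nu}, the system \eqref{eq:neck} is a fixed point problem for $w_1$ with Lipschitz constant $O(\delta+Lt^2)$. The value of the map at $w_1=0$ is $O(1/L)$. So there is a solution with $\|w_1\|=O(1/L)$, and its Lipschitz constant with respect to $h$ is $O(1/L)$. For each large $K'$, it is the only solution with $\|w\|\le K'$ and $\|w\sech s\|$ sufficiently small.

We define $\nu_t(h)=\nu(w)$. Since $\partial_sw_0(\pm L,\cdot)=\Lambda h^\pm+O(1/L)$, we obtain (a). Equivariance follows from uniqueness.

\subsection{Removing the defect}

The annulus $t(\Sigma+wV)$ is embedded, because $w$ is bounded and tends to $0$ on compact sets. Its flux, the integral of the outer conormal over the boundary, is
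\[
\Big(t^2\sum_\pm\int_{|z|=\rho} T_te_r,\ \ t\int(\nu^++\nu^-)\,d\theta\Big).
\]
Assume \eqref{eq:match}. By the first condition, the annulus has the same Cauchy data as the outer graphs. By the second condition and \eqref{eq:neck}, the flux vanishes. But the flux is also the integral of the mean curvature vector. So
\[
\iint\chi_0\,(\bm f\cdot N)\,\big(N+o(1)\big)\,ds\,d\theta=0,
\]
which forces $\bm f=0$. The annulus is therefore minimal, and it joins the outer graphs smoothly by elliptic regularity. This proves (b).

For (c), the right-hand side of \eqref{eq:scherk} is $r^2(1+O(r^2))$, where $r^2=y_1^2+y_2^2$. Since $\tau=t+O(t^3)$ and the frame is tilted by $O(t)$, the neck of the tower has the form $t(\Sigma+wV)$ with $w=O(t\cosh s)$, together with its derivatives. So $w$ lies in the uniqueness class. The tower is symmetric about the origin, which gives $\iint\chi_0wN=0$. It is minimal, so its flux vanishes. Hence $w$ solves \eqref{eq:neck} with $\bm f=0$, and \eqref{eq:match} follows.

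\section{Non-degeneracy}\label{sec:nondeg}

This section proves Proposition~\ref{prop:nondeg}. We first show that $\cJ$ can only degenerate through a kernel, and then that there is no symmetric kernel.

\subsection{Reduction to the towers}

On the cell $C_p$ and the sheet $k$, write $J=\xi_p\cdot\nabla U_k$ and $J'=\xi'_p\cdot\nabla U_k$. Apply Green's formula in \eqref{eq:J} on each cell, to the function $\dot U_k+J$, and on the complement of the cells. On the sheets $\pm$ we have $\Delta J'=\pm2\pi\xi'_p\cdot\nabla\delta_p$, and these contributions cancel the last sum in \eqref{eq:J}. We obtain
\begin{equation}\label{eq:cells}
\cJ(\x,\x')=\sum_k\int_\C\wh\omega_k\cdot\wh\omega_k'-\sum_{p,k}\int_{\partial C_p}\big(\dot U'_k\,\partial_{\rm n}J+\dot U_k\,\partial_{\rm n}J'+J\,\partial_{\rm n}J'\big),
\end{equation}
where $\partial_{\rm n}$ is the outer normal derivative. We take this as the definition of $\cJ$ for all $\x\in\cH$. It is symmetric in $\x$ and $\x'$: by the Cauchy--Riemann equations, $J\partial_{\rm n}J'-J'\partial_{\rm n}J$ is a constant multiple of the tangential derivative of $|\nabla U_k|^2$.

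Fix a ray and drop the index $\alpha$. Let $\Gamma_m$ be the side of $C_m$ that faces $C_{m+1}$. On $\Gamma_m$,
\begin{equation}\label{eq:S}
S_s=S_{sy}=0,\qquad S_y=\frac\kappa2\tanh\frac{\kappa y}2,\qquad S_{ss}=-\frac{\kappa^2}4\sech^2\frac{\kappa y}2.
\end{equation}
Write $\xi_m=(\xi_m^s+\ii\xi_m^y)e_\alpha$, and define
\[
\sigma_m=\xi^s_{m+1}-\xi^s_m,\qquad B_m=\int_{\Gamma_m}(\dot U^+-\dot U^-)\,S_{ss}\,dy.
\]

\begin{lemma}\label{lem:form}
We have
\begin{equation}\label{eq:local}
\Big|B_m-g_m\int_{\Gamma_m}S_{ss}\Big|+|\xi^y_{m+1}-\xi^y_m|\le C\sum_\pm\|\wh\omega^\pm\|_{L^2(C_m\cup C_{m+1})}+Ce^{-\epsilon m}\big(|\xi_m|+|\xi_{m+1}|\big).
\end{equation}
The form $\cJ$ extends to a bounded form on $\cH$, and there is a compact form $\mathcal K$ such that
\begin{equation}\label{eq:saddle}
\cJ(\x,\x')=\sum_k\int_\C\wh\omega_k\cdot\wh\omega_k'+\sum_{\alpha,m}(\sigma_mB'_m+B_m\sigma'_m)+\mathcal K(\x,\x').
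\end{equation}
\end{lemma}

\begin{proof}
The function $f_m=\dot U^+-\dot U^-+\xi_m\cdot\nabla(U^+-U^-)$ has gradient $\wh\omega^+-\wh\omega^-$ on $C_m$, and mean $g_m$ on the circle around the node. By the trace and Poincar\'e inequalities, the integral of $|f_m-g_m||S_{ss}|$ over either long side of $C_m$ is at most $C\|\wh\omega^+-\wh\omega^-\|_{L^2(C_m)}$. On $\Gamma_m$, by Lemma~\ref{lem:rays} and \eqref{eq:S},
\[
f_m=\dot U^+-\dot U^-+2\xi^y_mS_y,\qquad f_{m+1}-f_m=2(\xi^y_{m+1}-\xi^y_m)S_y,
\]
up to errors $O(e^{-\epsilon m})(|\xi_m|+|\xi_{m+1}|)$. Integrate the first relation against the even function $S_{ss}$, and the second against the odd function $S_yS_{ss}$. This gives \eqref{eq:local}. In particular $\x\mapsto B$ is bounded from $\cH$ to $\ell^2$.

Now consider the boundary terms in \eqref{eq:cells}. Those of a given cell form a bilinear form of finite rank. On the parts of $\partial C_m$ outside $\Gamma_{m-1}\cup\Gamma_m$ we have $\nabla^2U_k=O(e^{-\epsilon m})$. On $\Gamma_m$ we may replace $U_k$ by its asymptotic expression from Lemma~\ref{lem:rays}, with an error $O(e^{-\epsilon m})$. By \eqref{eq:growth}, the terms neglected in this way have summable norms, so they add up to a compact form.

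After this replacement only the sheets $\pm$ contribute, and on $\Gamma_m$
\[
J=\mathrm{const}\pm\xi^yS_y,\qquad\partial_sJ=\pm\xi^sS_{ss},
\]
with the same constant on both sheets. The sum of $J\partial_sJ'$ over the two sheets is odd in $y$, and integrates to zero. The remaining terms from $C_m$ and $C_{m+1}$ give $\sigma_mB'_m+B_m\sigma'_m$.
\end{proof}

\begin{lemma}\label{lem:fredholm}
If a sequence $\x$ tends to $0$ weakly in $\cH$ and $\cJ(\x,\cdot)\to0$ in $\cH^*$, then $\|\x\|\to0$.
\end{lemma}

\begin{proof}
We have $\mathcal K(\x,\cdot)\to0$. We test \eqref{eq:saddle} three times.

By \eqref{eq:S}, the restriction of $\frac12\partial_s(U^+-U^-)$ to $\partial C_m$ is $O(e^{-\epsilon m})$ in the Lipschitz norm. Subtract an equally small Lipschitz extension of this restriction, and call the result $\varphi_m$. Let $\bm e_m$ be the variation supported in $\overline{C_m}$ with $\dot U^\pm=\mp\varphi_m$ and $\xi_m=e_\alpha$, all other components being zero. It has $B=0$, and its $\wh\omega$ and $g$ are $O(e^{-\epsilon m})$.

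Take $\x'=\sum_{m>m_0}\eta_m\bm e_m$ with $\eta$ real and finitely supported. Then $\sigma'_m=\eta_{m+1}-\eta_m$ and $|\eta_m|\le m^{1/2}\|\sigma'\|_{\ell^2}$. So $\|\x'\|\le C\|\sigma'\|_{\ell^2}$, and the map $\sigma'\mapsto\wh\omega'$ is compact. Hence $\sum B_m\sigma'_m=o(1)\|\sigma'\|_{\ell^2}$. The sequences $\sigma'$ so obtained are all the finitely supported ones with sum zero, and they are dense in $\ell^2$. Thus $B\to0$ in $\ell^2$.

Next take $\x'=\x$. Since $\sigma$ is bounded in $\ell^2$, we get $\wh\omega_k\to0$ in $L^2$.

Finally take $\xi'=0$, and let $\dot U'^+$ be a sum of multiples of translates of one small bump function, centered at the midpoints of the $\Gamma_m$. We can prescribe $B'$, with $\|\x'\|\le C\|B'\|_{\ell^2}$. This gives $\sigma\to0$ in $\ell^2$.

Now \eqref{eq:local} shows that $(g_m)$ and $(\xi^y_{m+1}-\xi^y_m)$ tend to $0$ in $\ell^2$. The finitely many remaining terms of $\|\x\|^2$ tend to $0$ by weak convergence and compactness of the trace.
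\end{proof}

\subsection{The kernel and flags}\label{ssec:flags}

Let $\x\in\cH$ be symmetric, with $\cJ(\x,\cdot)=0$. Test variations with $\xi'=0$ show that $\dot U_k$ is harmonic off the nodes and that $v_k$ is harmonic near them. Then \eqref{eq:J} gives
\begin{equation}\label{eq:kernel}
\nabla v^+(p)=\nabla v^-(p)\qquad\text{for all }p\in Z.
\end{equation}

From here on, primes denote complex derivatives. Let $\phi_k=2\partial_zU_k$ and $\dot\phi_k=2\partial_z\dot U_k$, which are meromorphic functions. Let
\[
\cD_k=(\partial_z-\phi_k)\cdots(\partial_z-\phi_1),
\]
and let $\dot\cD_k$ be the first variation of this operator when each $\phi_l$ varies by $\dot\phi_l$. The function $Q_k$ is the Wronskian of $\Theta_1,\dots,\Theta_k$, where $\Theta_l=\Theta^{(l-1)}$. By the classical factorization formula of Frobenius, these $k$ functions span the kernel of $\cD_k$. In particular $\cD_n=\prod_j(\partial_z-\lambda_j)$.

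\begin{lemma}
$\dot\cD_n=0$.
\end{lemma}

\begin{proof}
Since $\cD_n$ is translation invariant, $\dot\cD_n$ does not change if we replace every $\dot\phi_l$ by $\gamma_l=\dot\phi_l+c\phi_l'$, with $c$ a constant.

Near $p\in Z_k$, take $c=\xi_p$. Then $\gamma_l=2\partial_zv_l$ is holomorphic. The only singular factors of $\cD_n$ combine into
\[
(\partial_z-\phi_{k+1})(\partial_z-\phi_k)=\partial_z^2-(\phi_k+\phi_{k+1})\partial_z+\phi_k\phi_{k+1}-\phi_k',
\]
whose coefficients are holomorphic by Proposition~\ref{prop:balance}. Their variations are holomorphic as well, since the residue of $\gamma_k\phi_{k+1}+\gamma_{k+1}\phi_k$ vanishes by \eqref{eq:kernel}. So $\dot\cD_n$ has entire coefficients.

Near a point $z_0$ outside the disks, take $c=X(z_0)$. By \eqref{eq:X} and \eqref{eq:v}, the norm of $\gamma_l$ in $L^2(D(z_0,\rho/2))$ tends to $0$ as $z_0\to\infty$. So do the coefficients of $\dot\cD_n$ at $z_0$. They vanish identically by the maximum principle.
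\end{proof}

On a small disk without nodes, solve $\cD_k\dot\Theta_k=-\dot\cD_k\Theta_k$ for each $k$. Then $\cD_k+\varepsilon\dot\cD_k$ annihilates $\Theta_l+\varepsilon\dot\Theta_l$ for all $l\le k$, to first order in $\varepsilon$. By the lemma, $\cD_n\dot\Theta_l=0$. So we can write
\[
\Theta_l+\varepsilon\dot\Theta_l=\sum_jm_{jl}(\varepsilon)e^{\lambda_jz},\qquad m_{jl}(0)=a_j\lambda_j^{l-1}.
\]
Let $\Delta_I(\varepsilon)$ be the minor of $(m_{jl})$ on the rows $I$ and the first $|I|$ columns. Since $\Delta_I(0)=a_IV_I\ne0$, we may define
\[
x_I=\Delta_I'(0)/\Delta_I(0),\qquad x_\emptyset=0.
\]
By Abel's formula for the Wronskian,
\begin{equation}\label{eq:flag}
\dot U_1+\dots+\dot U_k=\Re\Big(\frac1{Q_k}\sum_{|I|=k}x_Ic_Ie^{\lambda_Iz}\Big)
\end{equation}
up to constants. We remove the constants by adding to each $\dot\Theta_k$ a real multiple of $\Theta_k$.

As in Lemma~\ref{lem:rays}, it follows that along the ray $\alpha=(i,j)$, with $I=I_\alpha$,
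\begin{equation}\label{eq:limits}
g_{m}\to\Re(x_{Ii}+x_{Ij}-x_I-x_{Iij}),\qquad \xi_{m}\to-\frac{x_{Ii}-x_{Ij}}{\lambda_i-\lambda_j}.
\end{equation}
Call a set $J$ \emph{extremal} if, in some sector, it consists of the indices of the $|J|$ largest numbers $\Re(\lambda_lz)$. The four sets in \eqref{eq:limits} are extremal.

\begin{lemma}\label{lem:imaginary}
$\Re x_J=0$ for every extremal set $J$.
\end{lemma}

\begin{proof}
Fix $j$. In a given sector, let $J$ be the set of $l$ with $\Re(\lambda_lz)>\Re(\lambda_jz)$, and let $\beta_j=\Re(x_{Jj}-x_J)$. This is the limit of $\dot U_{|J|+1}$ in the sector. The first limit in \eqref{eq:limits} is zero because $g\in\ell^2$, so $\beta_j$ does not change when we cross a ray. Since $\x$ is symmetric, $\beta_j$ takes opposite values in opposite sectors. So $\beta_j=0$, and the lemma follows by induction on $|J|$.
\end{proof}

\subsection{Positivity}\label{ssec:positivity}

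For $i<j<l$ outside $I$, we have the Pl\"ucker relation
\[
\Delta_{Ij}\Delta_{Iil}=\Delta_{Ii}\Delta_{Ijl}+\Delta_{Il}\Delta_{Iij}.
\]
At $\varepsilon=0$ its terms are proportional to $\lambda_l-\lambda_i$, $\lambda_l-\lambda_j$ and $\lambda_j-\lambda_i$. Differentiating, we find that
\begin{equation}\label{eq:plucker}
(x_{Ii}+x_{Ijl},\ x_{Ij}+x_{Iil},\ x_{Il}+x_{Iij})=(a+b\lambda_i,\ a+b\lambda_j,\ a+b\lambda_l)
\end{equation}
for some $a,b\in\C$ depending on $I$ and $\{i,j,l\}$.

Translate the planes $x_3=\Re(\lambda_jz)$ vertically so that no four of them have a common point. Each triple $\{i,j,l\}$ then meets at a \emph{vertex}. We attach to the vertex the set $I$ of planes passing above it.

\begin{lemma}\label{lem:positive}
At every vertex, $b=0$.
\end{lemma}

\begin{proof}
Let $\area(z_1,z_2,z_3)=\Im(\overline z_1z_2+\overline z_2z_3+\overline z_3z_1)$, which is twice the oriented area of a triangle. Put
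\[
E(I;i,j)=\area(x_{Ii},x_{Ij},x_{Iij})=-E(I;j,i).
\]
At a vertex, order $i,j,l$ so that $\area(\lambda_i,\lambda_j,\lambda_l)>0$. Applying $\area$ to \eqref{eq:plucker} and expanding gives
\begin{equation}\label{eq:area}
|b|^2\area(\lambda_i,\lambda_j,\lambda_l)=\sum_{\rm cyclic}\big(E(I;i,j)-E(Il;i,j)\big).
\end{equation}

Now travel along the intersection line of the planes $i$ and $j$, in the horizontal direction $e_{(i,j)}$, and follow the set of planes above us. We have
\[
\Re\big((\lambda_l-\lambda_i)e_{(i,j)}\big)=\kappa\Im\frac{\lambda_l-\lambda_i}{\lambda_j-\lambda_i}.
\]
So at the vertex $\{i,j,l\}$ this set gains $l$ if $\area(\lambda_i,\lambda_j,\lambda_l)>0$, and loses $l$ otherwise. In both cases, the term of \eqref{eq:area} belonging to the pair $\{i,j\}$ is the value of $E(\cdot\,;i,j)$ before the vertex minus its value after it.

Summing \eqref{eq:area} over all vertices, the right-hand side therefore telescopes to
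\[
\sum_{i<j}\big(E(I_{(j,i)};i,j)-E(I_{(i,j)};i,j)\big).
\]
Each of these triangles lies on the imaginary axis by Lemma~\ref{lem:imaginary}, so the sum is zero. Every term on the left-hand side is non-negative, and hence $b=0$.
\end{proof}

By Lemma~\ref{lem:positive}, $x_{Ii}-x_{Ij}=x_{Iil}-x_{Ijl}$ at each vertex. So the difference $x_{Ii}-x_{Ij}$ is the same at both ends of the line $\{i,j\}$. By \eqref{eq:limits}, $\xi$ has the same limit along two opposite rays. These limits are also opposite, by symmetry. So they vanish, that is, $x_{Ii}=x_{Ij}$ on every ray. Consequently $x_J$ depends only on $|J|$ when $J$ is extremal. After adding imaginary multiples of $\Theta_k$ to $\dot\Theta_k$, which does not affect \eqref{eq:flag}, we have $x_J=0$ for all extremal $J$.

When $z$ makes a half turn, the ordering of the numbers $\Re(\lambda_lz)$ is reversed by $\binom n2$ adjacent transpositions. They form a reduced word for the longest permutation, and $x$ vanishes on all initial segments of the orderings along this word. A commutation move does not change the family of these segments. A braid move replaces one segment $Ij$ by $Iil$, or conversely, while $Ii$, $Il$, $Iij$ and $Ijl$ belong to the family. By \eqref{eq:plucker}, $x$ vanishes on the new segment too.

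Any two reduced words of a permutation are related by such moves \cite[Theorem 3.3.1]{BB}, and every ordering occurs along some reduced word for the longest permutation. So $x_I=0$ for all $I$. By \eqref{eq:flag} we get $\dot U=0$, and hence $\x=0$.

\subsection{Conclusion}

\begin{proof}[Proof of Proposition~\ref{prop:nondeg}]
We have shown that $\cJ$ has no kernel among symmetric variations. With Lemma~\ref{lem:fredholm}, this gives
\[
\|\x\|\le C\|\cJ(\x,\cdot)\|_{\cH^*}
\]
for symmetric $\x$. The form $\cJ$ is self-adjoint and invariant under the involution. So it is an isomorphism from the symmetric variations onto the invariant functionals.

Now let $\cJ(\x,\cdot)\in\cY$, with data $(f_k,b_k)$. Then $v^\pm$ are harmonic in the disks, $-\Delta\dot U_k=f_k$ in $\Omega_k$, and the radial derivative of $\dot U_k$ jumps by $-b_k$ across $\partial\Omega_k$. For $z_0\in\Omega_k$, apply the local Schauder estimate for this transmission problem to $\dot U_k+X(z_0)\cdot\nabla U_k$ on $D(z_0,\rho/2)$. The gradient of this function differs from $\omega_k$ by $\nabla^2U_k\,(X-X(z_0))$, which is controlled by \eqref{eq:X}. Squaring and integrating in $z_0$ gives
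\[
|\omega_k|_1\le C\big(\|\x\|+\|\cJ(\x,\cdot)\|_\cY\big).
\]
So $\x\in\cX$, and $\cJ$ has a bounded inverse from $\cY$ to $\cX$.
\end{proof}

\end{document}
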